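\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbE}{\mathbb E}
\newcommand{\calA}{\mathcal A}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calH}{\mathcal H}
\newcommand{\calM}{\mathcal M}
\newcommand{\calT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Schr\"odinger operators with a single period]{Ballistic transport and absolutely continuous spectrum for Schr\"odinger operators with a single period}
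\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger operators on $\bbZ^d$ and $\bbR^d$ with bounded stationary potentials that are periodic in one coordinate. In the other coordinates the potential may be random, quasi-periodic, or quasicrystalline, and it need not be small, smooth, or decaying. We prove that, almost surely, every non-zero compactly supported state has a non-zero absolutely continuous component and, if its energy is finite, a non-zero asymptotic velocity along the period. For ergodic potentials on $\bbR^2$ and $\bbR^3$, the absolutely continuous spectrum contains a half-line, on every subinterval of which there is ballistic transport. As a consequence, in these dimensions the Bethe--Sommerfeld property holds for every bounded potential that has one non-zero period.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation and main results}
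Schr\"odinger operators
\[
H=H_0+V
\]
whose potentials are periodic in only some of the variables have been studied as models of surfaces and waveguides; see \cite{BDKMY,BDMY,DS,FK,HR}. Such an operator conserves a quasimomentum, and one expects waves to travel along the periodic directions as they do in a crystal. Black, Damanik, Malinovitch, and Young \cite{BDMY} confirmed this for potentials on $\bbZ^2$ that are supported in a strip, and together with Kuchment \cite{BDKMY} they treated surface states in the continuum. In both works the potential vanishes far from the guide, so that the Floquet fibers are local perturbations of an explicit operator.

In this paper, we ask how much the period accomplishes by itself, when the potential fills the whole space. Examples include disordered bundles of periodic fibers, aperiodic stacks of crystalline layers, and decagonal quasicrystals. For these media the fibers are themselves random or almost periodic operators, and even their spectral type is in general unknown. We show that, whatever the fibers do, one period forces ballistic transport and absolutely continuous spectrum.

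Let us describe the setting. Let $\bbG$ be $\bbZ$ or $\bbR$, let $d\geq2$, and write points of $\bbG^d$ as $r=(x,y)$ with $x\in\bbG^{d-1}$ and $y\in\bbG$. On $\calH=L^2(\bbG^d)$ we take $H_0=-\Delta$ if $\bbG=\bbR$, and $(H_0\psi)(r)=\sum_{|r'-r|=1}\psi(r')$ if $\bbG=\bbZ$. A \emph{stationary potential} is a family
\[
V_\omega(r)=f(\theta_r\omega),\qquad \omega\in\Omega,
\]
where $\theta$ is a jointly measurable, measure-preserving action of $\bbG^d$ on a standard probability space $\Omega$, and $f:\Omega\to[-M,M]$ is measurable. It is \emph{ergodic} if the action is. We call it \emph{partially periodic} if for some positive $L\in\bbG$
\begin{equation}\label{eq:period}
V_\omega(x,y+L)=V_\omega(x,y)\qquad\text{for all }\omega,x,y.
\end{equation}
Models that are stationary only under a lattice of translations are included, by shifting the origin at random. We write $H=H_\omega=H_0+V_\omega$.

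Let $\vec Q=(X,Y)$ be the position operator, and set $A_H(t)=e^{itH}Ae^{-itH}$. The admissible initial states are $\calD=D(\vec Q)$ on $\bbZ^d$ and $\calD=D(\vec Q)\cap H^1(\bbR^d)$ on $\bbR^d$. Following \cite{BDMY}, a state $\psi\in\calD$ exhibits \emph{ballistic transport} if $t^{-1}\vec Q_H(t)\psi$ has a non-zero limit in norm as $t\to\infty$. The transport is \emph{directional} if the $X$-components of this limit vanish.

Our main theorem holds in every dimension and at every coupling.

\begin{theorem}\label{thm:main}
Let $V$ be a partially periodic stationary potential on $\bbZ^d$ or $\bbR^d$. Then the following statements hold for almost every $\omega$.
\begin{enumerate}
\item The limit $\lim_{t\to\infty}t^{-1}\vec Q_H(t)\psi$ exists for every $\psi\in\calD$.
\item Every non-zero $\psi\in\calD$ that is supported in a half-space $\{y\geq c\}$ or $\{y\leq c\}$ exhibits ballistic transport, with
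\[
\lim_{t\to\infty}\frac1tY_H(t)\psi\neq0 .
\]
\item Every non-zero $\psi\in\calH$ that is supported in such a half-space has a non-zero projection onto $\calH_{\mathrm{ac}}(H)$.
\end{enumerate}
On $\bbZ^d$ we have in addition
\begin{equation}\label{eq:speed}
\bbE\Big\|\lim_{t\to\infty}\frac1tY_H(t)\delta_0\Big\|^2\geq(2d+M)^{-2(L-1)}.
\end{equation}
\end{theorem}

In particular, the theorem applies to all compactly supported states. The power of $M$ in \eqref{eq:speed} is optimal, already for potentials that depend only on $y$ \cite{ADFS}.

The following case illustrates the effect of a period. The Anderson model on $\bbZ^d$ is localized at large disorder \cite{AW}, and a recent preprint \cite{OA2} obtains pure point spectrum on $\bbZ^2$ at every disorder. Repeating the potential in one direction, with a period of any length, changes this.

\begin{corollary}\label{cor:anderson}
Let $V(x,y)$, for $x\in\bbZ^{d-1}$ and $0\leq y<L$, be independent and uniformly distributed on $[-M,M]$, and extend $V$ to $\bbZ^d$ by \eqref{eq:period}. Almost surely, $H$ has non-empty absolutely continuous spectrum and every non-zero finitely supported state exhibits ballistic transport. If $M$ is sufficiently large, this transport is directional.
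\end{corollary}

In the continuum we can also locate energies at which the transport takes place.

\begin{theorem}\label{thm:high}
Let $V$ be a partially periodic ergodic potential on $\bbR^d$. Then $\sigma_{\mathrm{ac}}(H)$ is almost surely unbounded. If $d\in\{2,3\}$, there is a non-random $E_0$ such that almost surely:
\begin{enumerate}
\item $\one_S(H)\calH_{\mathrm{ac}}(H)\neq\{0\}$ for every Borel set $S\subset[E_0,\infty)$ of positive Lebesgue measure. In particular,
\[
[E_0,\infty)\subset\sigma_{\mathrm{ac}}(H).
\]
\item For every non-empty open interval $I\subset[E_0,\infty)$, some state in $\calD\cap\Ran\one_I(H)$ exhibits ballistic transport.
\end{enumerate}
For $d=2$ one may take $E_0=CL^{-2}(1+L^2M)^4$, with an absolute constant $C$.
\end{theorem}

From this we deduce a statement that involves no stationarity at all.

\begin{theorem}\label{thm:BS}
Let $d\in\{2,3\}$, and let $V\in L^\infty(\bbR^d)$ be real-valued and invariant under one non-zero translation. Then the spectrum of $-\Delta+V$ contains a half-line.
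\end{theorem}

The period cannot be dropped, since there are limit-periodic potentials on $\bbR^d$ whose spectrum has measure zero \cite{DFG}.

We also note what is not proved here. Theorem~\ref{thm:main} does not assert that the spectrum is purely absolutely continuous, and we do not obtain a half-line when $d\geq4$. Moreover, a single waveguide is not stationary, so Theorem~\ref{thm:main} complements the results of \cite{BDKMY,BDMY} and does not contain them.

\subsection{Prior work}
For fully periodic potentials, absolute continuity is due to Thomas \cite{Th} and ballistic transport to Asch--Knauf \cite{AK}; see \cite{DLY,Fi} for the lattice. The spectral and dynamical results for partially periodic operators in \cite{BDKMY,BDMY,DS,FK,HR} require the medium to be asymptotically free or periodic in the transverse directions. We are not aware of an earlier general result on transport or absolutely continuous spectrum for the class considered here, outside of situations in which the variables separate.

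For multi-dimensional ergodic operators, delocalization has mostly been established by perturbative methods. Karpeshina--Lee--Shterenberg--Stolz \cite{KLSS} proved time-averaged ballistic lower bounds for certain limit-periodic and quasi-periodic potentials on $\bbR^2$. Karpeshina--Parnovski--Shterenberg \cite{KPS1,KPS2} obtained such bounds, as well as a half-line of absolutely continuous spectrum, for quasi-periodic trigonometric polynomials on $\bbR^d$ with generic frequencies. The preprint \cite{OA1} obtains absolutely continuous spectrum for the Anderson model at weak disorder when $d\geq3$. These works need no exact period. Our results need one, but they allow every bounded stationary potential that has it, and they give strong convergence of $t^{-1}\vec Q_H(t)$.

The Bethe--Sommerfeld conjecture for fully periodic potentials was proved by Popov--Skriganov \cite{PS} and Dahlberg--Trubowitz \cite{DT} for $d=2$, by Skriganov \cite{Sk} for $d=3$, by Helffer--Mohamed \cite{HM} for $d=4$, and by Parnovski \cite{Pa} for smooth potentials in all dimensions. The closest predecessor of Theorem~\ref{thm:BS} that we know is due to Skriganov--Sobolev \cite{SS}, who treated limit-periodic potentials whose periodic components have a period in common. Our proof uses the idea, which goes back to \cite{DT} and is also central in \cite{HM}, of examining the Fourier coefficients of the counting function with respect to the quasimomentum.

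\subsection{Overview of the proofs}
Translation invariance in $y$ does not by itself produce transport, as the Landau Hamiltonian shows. In the periodic theory the additional input comes in two steps. The velocity is the derivative of a band function, and Thomas' estimate at complex quasimomentum shows that no band function is constant. Thomas' estimate is still true in our setting, but there are no band functions to which it could be applied.

We replace bands by invariant subspaces. Consider the states of zero asymptotic velocity that are supported in $\{y\geq0\}$. Translation by $L$ acts on them as a unilateral shift, so they are generated by a wandering subspace, as in Halmos' proof of the Beurling--Lax theorem \cite{Ha}. By finite speed of propagation, the resolvent acts in the resulting coordinates through a function $F(k)$ that is analytic in a wide strip. Its traces per unit transverse volume, $\tau(F(k)^m)$, take the place of the band functions. A continuity equation shows that they are constant, because the velocity vanishes. At the complex quasimomentum of Thomas, they are also moments of an operator with no spectrum on $(0,\infty)$. These two facts are compatible only if the subspace is trivial.

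Two general facts about the asymptotic velocity connect this argument with the theorems: it exists almost surely, and it vanishes on the singular subspace. The first follows from Lance's noncommutative ergodic theorem \cite{La}. The second is in the spirit of commutator criteria for absolutely continuous spectrum \cite{Pu} and of related results on edge currents \cite{BW}. We use both only as tools, and include proofs.

Finally, the continuity equation expresses the current at energy $E$, weighted by a Fourier mode in $k$, through a Fourier coefficient of the counting function of the fibers. For $H_0$ one of the first two coefficients is of size $E^{(d-1)/4}$. We show that for $d\leq3$ a bounded ergodic potential cannot cancel it.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} introduces the Floquet fibers, the traces, and the asymptotic velocity. Section~\ref{sec:analytic} contains the main argument. In Section~\ref{sec:transport} we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:anderson}, and in Section~\ref{sec:high} we prove Theorems~\ref{thm:high} and~\ref{thm:BS}. The two facts about the asymptotic velocity are proved in Appendices~\ref{app:exist} and~\ref{app:sing}.

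\section{Preliminaries}\label{sec:prelim}
When $\bbG=\bbR$ we rescale so that $L=1$. Let $(T_r\psi)(r')=\psi(r'-r)$, and let $U=T_{(0,L)}$, which commutes with $H$. Let $\chi_n$ be multiplication by the indicator of the slab $\{nL\leq y<(n+1)L\}$, so that $\chi_n=U^n\chi_0U^{-n}$. We put
\[
\Lambda=\sum_{n\geq0}\chi_n,\qquad \widetilde Y=\sum_{n\in\bbZ}n\chi_n .
\]

\subsection{The Floquet fibers}
Identify $\Ran\chi_0$ with the $L^2$ space of the cylinder $\bbG^{d-1}\times(\bbG/L\bbZ)$. The partial Floquet transform
\begin{equation}\label{eq:floquet}
\psi\longmapsto e^{-iky/L}\sum_{n\in\bbZ}e^{-ikn}\chi_0U^{-n}\psi,\qquad k\in[0,2\pi),
\end{equation}
is unitary for the measure $dk/2\pi$ and decomposes $H$ into the fibers $H(k)=H_0(k)+V$. Here $H_0(k)$ is the Fourier multiplier on the cylinder with symbol
\[
|\xi|^2+(k+2\pi j)^2\quad(\bbG=\bbR),\qquad\quad
\sum_{l=1}^{d-1}2\cos\xi_l+2\cos\frac{k+2\pi j}{L}\quad(\bbG=\bbZ),
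\]
where $\xi$ is dual to $x$ and the integer $j$ labels the modes in $y$. These formulas define an analytic family $H(k)$ for all complex $k$. The following is Thomas' estimate \cite{Th}.

\begin{proposition}\label{pr:thomas}
There is $\gamma>0$ such that, with $\kappa=\frac\pi2-i\gamma$,
\[
\|(H_\omega(\kappa)-E)^{-1}\|\leq1\qquad\text{for all }E\in\bbR\text{ and }\omega\in\Omega.
\]
\end{proposition}
\begin{proof}
The imaginary part of the symbol of $H_0(\kappa)$ has modulus at least $\pi\gamma$ on $\bbR^d$, and at least $2\sin(\frac{\pi}{2L})\sinh(\frac\gamma L)$ on $\bbZ^d$. Choose $\gamma$ so that this is at least $M+1$, and sum the Neumann series in $V$.
\end{proof}

We fix this $\kappa$ and set
\[
\beta=3\gamma,\qquad
a=\begin{cases}M+\beta^2,&\bbG=\bbR,\\ e^\beta(2d+M),&\bbG=\bbZ,\end{cases}
\qquad R=(H+a)^{-1}.
\]
The operator $R$ is bounded, positive, and injective. Moreover, $H(k)+a$ is invertible for $|\Im k|<\beta$. Indeed, on $\bbR^d$ the symbol of $H_0(k)$ has real part at least $-|\Im k|^2$, and on $\bbZ^d$ we have $\|H(k)\|<a$.

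\begin{lemma}\label{lem:prop}
For each $n\geq0$ there is a bounded function $A_n$ of $H$ such that $\|R-A_n\|\leq Ce^{-\beta n}$ and $A_n$ maps functions supported in $\{y\geq c\}$ to functions supported in $\{y\geq c-nL\}$.
\end{lemma}
\begin{proof}
On $\bbZ^d$, take $A_n=\sum_{j=0}^n(-H)^ja^{-j-1}$. On $\bbR^d$ we have
\[
R=\frac1\beta\int_0^\infty e^{-\beta s}\cos\big(s\sqrt{H+M}\big)\,ds.
\]
Restrict the integral to $[0,n]$, and use that the wave equation propagates with speed one.
\end{proof}

\subsection{Traces}
Let $\calA$ be the von Neumann algebra of essentially bounded measurable families $A=(A_\omega)$ of operators on $\calH$ such that, almost surely,
\[
A_{\theta_r\omega}=T_r^*A_\omega T_r\qquad\text{for all }r\in\bbZ^{d-1}\times\{0\}.
\]
We identify families that agree almost surely, and $\|A\|$ denotes the essential supremum of $\|A_\omega\|$. The algebra contains $U$, $V$, the $\chi_n$, bounded Fourier multipliers, and bounded functions of $H$. Polar decompositions and countable suprema and infima of projections in $\calA$ are computed separately for almost every $\omega$. Let $\calM=\{A\in\calA:AU=UA\}$. With $\calC=([0,1)\cap\bbG)^{d-1}\times\bbG$, define
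\[
\tau(A)=\bbE\Tr(\one_\calC A\one_\calC)\quad(0\leq A\in\calA),\qquad\quad
\calT(A)=\tau(\chi_0A\chi_0)\quad(0\leq A\in\calM).
\]
These are the trace per unit transverse volume and the trace per cell. They are faithful, normal, and semifinite traces; see \cite{LPV} for this standard construction. We have
\begin{equation}\label{eq:Rd}
\calT(R^d)<\infty.
\end{equation}
On $\bbZ^d$ this holds because $\calT(1)=L$. On $\bbR^d$ it follows from the bound $e^{sM}(4\pi s)^{-d/2}$ on the kernel of $e^{-sH}$.

For either trace, $L^p$ denotes the associated space, with norm $\|A\|_p=\tau(|A|^p)^{1/p}$ or $\calT(|A|^p)^{1/p}$. We use H\"older's inequality, cyclicity, and the following standard facts \cite{BK,FaK}. They hold for every faithful normal semifinite trace, and we state them for $\tau$. The letters $p,q,p_n$ denote projections.
\begin{itemize}
\item[(T1)] Let $B\in L^1$. If $C_n$ is bounded and $C_n\to C$ strongly, then $\tau(BC_n)\to\tau(BC)$. If $p_n\uparrow1$, then $p_nBp_n\to B$ in $L^1$.
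\item[(T2)] If some element of the algebra maps $\Ran p$ injectively into $\Ran q$, then $\tau(p)\leq\tau(q)$. For all $p$ and $q$ we have $\tau(p\vee q)\leq\tau(p)+\tau(q)$ and $\tau(p)\leq\tau(p\wedge q^\perp)+\tau(q)$.
\item[(T3)] If $A\geq0$ and $s\geq1$, then $\tau((pAp)^s)\leq\tau(pA^sp)$.
\end{itemize}

\subsection{The asymptotic velocity}
Let $\vec P=i[H_0,\vec Q]$, with last component $P^y$, and write
\[
\langle A\rangle_t=\frac1t\int_0^tA_H(s)\,ds .
\]
For $\psi\in\calD$ we have $e^{-itH}\psi\in\calD$ and
\begin{equation}\label{eq:heis}
\frac1t\vec Q_H(t)\psi=\frac1t\vec Q\psi+\langle\vec P\rangle_t\psi;
\end{equation}
see \cite{AK,RS} for the continuum and \cite{DLY,Fi} for the lattice.

\begin{proposition}\label{pr:exist}
Almost surely, $\langle\vec P\rangle_t\psi$ converges as $t\to\infty$ for every $\psi$ in the form domain of $H$.
\end{proposition}

We denote the last component of the limit by $v\psi$. It is convenient to work with the bounded operator
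\[
\Gamma=RvR=\operatorname*{s-lim}_{t\to\infty}\langle RP^yR\rangle_t\in\calM .
\]
Both $v$ and $\Gamma$ commute with $e^{isH}$, and $\Gamma$ is self-adjoint. On the form domain we have $\Gamma\psi=R^2v\psi$, so $v\psi=0$ if and only if $\Gamma\psi=0$.

Let $P_{\mathrm s}$ be the projection onto $\calH_{\mathrm{ac}}(H)^\perp$. It is measurable in $\omega$ \cite[Ch.~V]{CL}, and for each $\omega$ it is a spectral projection of $H_\omega$. Hence it belongs to $\calM$ and commutes with $\Gamma$.

\begin{proposition}\label{pr:sing}
We have $\Gamma P_{\mathrm s}=0$.
\end{proposition}

\section{Analytic variation of invariant subspaces}\label{sec:analytic}
The aim of this section is the following substitute for the non-constancy of band functions.

\begin{theorem}\label{thm:rigid}
Let $Z\in\calM$ be a projection that commutes with $H$. If $\Gamma Z=0$, then $Z\wedge\Lambda=0$. That is, almost surely, $\Ran Z_\omega$ contains no non-zero function supported in $\{y\geq0\}$.
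\end{theorem}

Until the last step of the proof, $Z\in\calM$ is any projection that commutes with $H$. In particular, the constructions apply to $Z=1$. Proposition~\ref{pr:sing} is not used in this section.

\subsection{The wandering subspace}
Set
\[
K_n=U^n(Z\wedge\Lambda)U^{-n},\qquad W=K_0-K_1,\qquad W_n=U^nWU^{-n},\qquad \Pi=\sum_{n\in\bbZ}W_n.
\]
The range of $K_n$ consists of the functions in $\Ran Z$ that are supported in $\{y\geq nL\}$. Thus $K_n$ decreases to $0$ as $n\to\infty$, the projections $W_n$ are mutually orthogonal, and $\Pi=\sup_nK_n$. It follows that $\Pi\in\calM$ and $Z\wedge\Lambda\leq\Pi\leq Z$. By Lemma~\ref{lem:prop},
\begin{equation}\label{eq:causal}
A_n\Ran K_l\subset\Ran K_{l-n}.
\end{equation}
So $\Ran\Pi$ is invariant under $R=\lim A_n$, and therefore $\Pi$ commutes with $H$. For $Z=1$ we have $W_n=\chi_n$ and $\Pi=1$.

The trace per cell on $\Ran\Pi$ may be computed with $W$ in place of $\chi_0$:
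\begin{equation}\label{eq:traceW}
\tau(WAW)=\calT(\Pi A\Pi)\qquad\text{if }A\in\calM\text{ is positive or lies in }L^1(\calT).
\end{equation}
Indeed, for $B\in\calM$,
\[
\tau(WB^*BW)=\sum_n\tau(\chi_nBWB^*\chi_n)=\sum_n\tau(\chi_0BW_{-n}B^*\chi_0)=\calT(B\Pi B^*)=\calT(\Pi B^*B\Pi),
\]
and the second case follows by linearity. Now define
\[
F_n=WU^{-n}RW,\qquad F(k)=\sum_{n\in\bbZ}e^{-ikn}F_n .
\]

\begin{lemma}\label{lem:F}
We have $\|F_n\|\leq Ce^{-\beta|n|}$ and $\|F_n\|_{2d}\leq Ce^{-\beta|n|/2}$. In particular, $F(k)$ is analytic for $|\Im k|<\beta$. For integers $m\geq2d$ and for $|\Im k|<\beta/2$,
\begin{equation}\label{eq:Fm}
F(k)^m=\sum_{j\in\bbZ}e^{-ikj}\,WU^{-j}R^mW
\end{equation}
with absolute convergence in $L^1(\tau)$, and hence
\begin{equation}\label{eq:trFm}
\tau(F(k)^m)=\sum_{j\in\bbZ}e^{-ikj}\,\calT(U^{-j}R^m\Pi).
\end{equation}
\end{lemma}
\begin{proof}
Let $n\geq1$. By \eqref{eq:causal}, the range of $U^nA_{n-1}W$ lies in $\Ran K_1$, which is orthogonal to $\Ran W$. So $F_{-n}=WU^n(R-A_{n-1})W$, and the first bound follows because $F_n=F_{-n}^*$. Next, (T3), \eqref{eq:traceW}, and \eqref{eq:Rd} give, for all $n$,
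\[
\|F_n\|_d^d\leq\|RW\|_d^d=\tau\big((WR^2W)^{d/2}\big)\leq\tau(WR^dW)\leq\calT(R^d)<\infty.
\]
The second bound follows from $\|F_n\|_{2d}^2\leq\|F_n\|\,\|F_n\|_d$.

Since $\sum_nU^nWU^{-n}=\Pi$ commutes with $R$, the $m$-fold convolution of the sequence $(F_n)$ is $(WU^{-j}R^mW)_j$. H\"older's inequality now gives \eqref{eq:Fm}, and \eqref{eq:traceW} gives \eqref{eq:trFm}.
\end{proof}

\subsection{A continuity equation}
We next relate the coefficients in \eqref{eq:trFm} to the velocity. For real $h$, let
\[
D_h=\sum_ne^{ihn}W_n,\qquad G_h=D_h^*RD_h=\sum_je^{-ihj}G^{(j)},\qquad G^{(j)}=\sum_nW_{n+j}RW_n\in\calM .
\]
We have $|G^{(j)}|=\sum_nU^n|F_j|U^{-n}$. So $\|G^{(j)}\|=\|F_j\|$, and by \eqref{eq:traceW} the $L^{2d}(\calT)$ norm of $G^{(j)}$ equals $\|F_j\|_{2d}$. By Lemma~\ref{lem:F}, the map $h\mapsto G_h$ is smooth both in $\calM$ and in $L^{2d}(\calT)$. It satisfies $G_0=R\Pi$, and we denote its derivative at $0$ by $\dot G$.

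For $Z=1$, this family is $R_h=e^{-ih\widetilde Y}Re^{ih\widetilde Y}$, and we denote its derivative at $0$ by $\dot R$. The function $b=Y/L-\widetilde Y$ is bounded and periodic, so $b\in\calM$. Writing $e^{ih\widetilde Y}=e^{ihY/L}e^{-ihb}$, we find
\[
\dot R=-L^{-1}RP^yR+i[b,R].
\]
Let $B\in\calM\cap L^1(\calT)$ commute with $H$. By cyclicity, $\calT(B[b,R])=0$ and $\calT(BRP^yR)=\calT(B\langle RP^yR\rangle_t)$ for all $t$. Letting $t\to\infty$ with (T1), we obtain
\begin{equation}\label{eq:Rdot}
\calT(B\dot R)=-L^{-1}\calT(B\Gamma).
\end{equation}

\begin{proposition}\label{pr:cont}
For all integers $m\geq2d$ and $j$,
\begin{equation}\label{eq:cont}
\calT(U^{-j}R^{m-1}\Pi\,\Gamma)=\frac{ijL}{m}\,\calT(U^{-j}R^m\Pi).
\end{equation}
\end{proposition}
\begin{proof}
Let $B=U^{-j}R^{m-1}\Pi$, which lies in $L^1(\calT)$ and commutes with $H$. We first show that
\begin{equation}\label{eq:gauge}
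\calT(B\dot R)=\calT(B\dot G).
\end{equation}
Put $C_h=e^{-ih\widetilde Y}D_h$. Since $D_hU=e^{ih}UD_h$ and $e^{-ih\widetilde Y}U=e^{-ih}Ue^{-ih\widetilde Y}$, the contraction $C_h$ belongs to $\calM$. It satisfies $C_h\Pi=C_h$ and converges strongly to $\Pi$ as $h\to0$. Because $D_hD_h^*=\Pi$ commutes with $R$, we have $R_hC_h=C_hG_h$. Therefore
\[
0=\calT\big(B(R_hC_h-C_hG_h)\big)=\calT\big(B[R,C_h]\big)+h\,\calT\big(B(\dot RC_h-C_h\dot G)\big)+O(h^2).
\]
The first term on the right vanishes by cyclicity. Divide by $h$ and let $h\to0$. By (T1) and $\Pi B=B\Pi=B$, this gives \eqref{eq:gauge}.

Next, $G_h^m=D_h^*R^mD_h$, while $D_hW=W$ and $WU^{-j}D_h^*=e^{-ihj}WU^{-j}$. Two applications of \eqref{eq:traceW} yield
\[
\calT(U^{-j}G_h^m)=\tau(WU^{-j}D_h^*R^mD_hW)=e^{-ihj}\,\calT(U^{-j}R^m\Pi).
\]
By H\"older's inequality we may differentiate at $h=0$. As $U$ is central in $\calM$, we get
\[
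m\,\calT(B\dot G)=-ij\,\calT(U^{-j}R^m\Pi).
\]
Combining this with \eqref{eq:gauge} and \eqref{eq:Rdot} proves the claim.
\end{proof}

\subsection{Complex quasimomentum}
Let $R(k)=\sum_ne^{-ikn}\chi_0U^{-n}R\chi_0$ be the function $F(k)$ associated with $Z=1$. For real $k$, the Floquet transform \eqref{eq:floquet} shows that
\[
R(k)=e^{iky/L}(H(k)+a)^{-1}e^{-iky/L}\qquad\text{on }\Ran\chi_0 .
\]
Both sides are analytic for $|\Im k|<\beta$, so the identity holds at $k=\kappa$. For $w>0$,
\[
\big(w-(H(\kappa)+a)^{-1}\big)^{-1}=w^{-1}+w^{-2}\big(H(\kappa)+a-w^{-1}\big)^{-1}.
\]
By Proposition~\ref{pr:thomas}, we conclude that
\begin{equation}\label{eq:resolventset}
(0,\infty)\text{ lies in the resolvent set of }R(\kappa)\text{ in the algebra }\chi_0\calA\chi_0 .
\end{equation}
We now compare $R(\kappa)$ with $F(\kappa)$ for general $Z$. Let $\zeta=e^{-i\kappa}$, so that $|\zeta|=e^{-\gamma}<1$, and define
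\[
\Theta=\sum_{n\geq0}\zeta^n\Theta_n\in\chi_0\calA W,\qquad \Theta_n=\chi_0U^{-n}W .
\]
Note that $\Theta_n=0$ for $n<0$, because $W\leq\Lambda$.

\begin{lemma}\label{lem:theta}
The operator $\Theta$ is injective on $\Ran W$, and $R(\kappa)\Theta=\Theta F(\kappa)$.
\end{lemma}
\begin{proof}
Fix $\omega$, and suppose that $\varphi\in\Ran W$ satisfies $\Theta\varphi=0$. The vector
\[
u=\sum_{j\geq0}\zeta^jU^{-j-1}\varphi
\]
lies in $\Ran Z$. For $n<0$,
\[
\chi_0U^{-n}u=\sum_{j\geq0}\zeta^j\Theta_{n+j+1}\varphi=\zeta^{-n-1}\Theta\varphi=0.
\]
Thus $u$ is supported in $\{y\geq0\}$, so $u\in\Ran K_0$ and $W_{-1}u=0$. But the $j$th term of $u$ lies in $\Ran W_{-j-1}$, so $W_{-1}u=U^{-1}\varphi$. Hence $\varphi=0$.

For the second claim we expand $\chi_0U^{-j}RW$ in two ways. Inserting $1=\sum_n\chi_n$ to the right of $R$, or $\Pi=\sum_nW_n$ to its left, gives
\[
\sum_n\big(\chi_0U^{-(j-n)}R\chi_0\big)\Theta_n=\chi_0U^{-j}RW=\sum_n\Theta_{j-n}F_n .
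\]
Multiply by $\zeta^j$ and sum over $j$. Both double series converge absolutely by Lemma~\ref{lem:F}, since $0<\gamma<\beta$.
\end{proof}

The operator $\Theta$ need not be bounded below. It nevertheless preserves traces.

\begin{lemma}\label{lem:similar}
Let $q$ be the projection onto the closure of $\Ran\Theta$. Then
\[
\tau\big(qR(\kappa)^m\big)=\tau\big(F(\kappa)^m\big)\qquad\text{for all }m\geq2d.
\]
\end{lemma}
\begin{proof}
Since $\gamma<\beta/2$, both $R(\kappa)^m$ and $F(\kappa)^m$ lie in $L^1(\tau)$ by Lemma~\ref{lem:F}. Let $\Theta=J|\Theta|$ be the polar decomposition. By Lemma~\ref{lem:theta} we have $J^*J=W$ and $JJ^*=q$, and $B=J^*R(\kappa)^mJ$ satisfies $B|\Theta|=|\Theta|F(\kappa)^m$. With $p_l=\one_{[1/l,\infty)}(|\Theta|)$, it follows that
\[
(p_lBp_l)(|\Theta|p_l)=(|\Theta|p_l)\big(p_lF(\kappa)^mp_l\big).
\]
As $|\Theta|p_l$ is invertible in $p_l\calA p_l$, we get $\tau(Bp_l)=\tau(F(\kappa)^mp_l)$. By injectivity, $p_l\uparrow W$. So (T1) gives $\tau(F(\kappa)^m)=\tau(B)=\tau(qR(\kappa)^m)$.
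\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}
Suppose now that $\Gamma Z=0$. Then $\Pi\Gamma=0$, and Proposition~\ref{pr:cont} shows that only the term $j=0$ survives in \eqref{eq:trFm}. By Lemma~\ref{lem:similar},
\begin{equation}\label{eq:moments}
\tau\big(qR(\kappa)^m\big)=\calT(R^m\Pi)\qquad\text{for all }m\geq2d.
\end{equation}
Define
\[
\nu(S)=\calT\big(R^{2d}\one_S(R)\Pi\big),\qquad \Phi(w)=\tau\big(qR(\kappa)^{2d}(w-R(\kappa))^{-1}\big).
\]
Here $\nu$ is a finite positive measure on $(0,\|R\|]$, and $\Phi$ is analytic on the resolvent set of $R(\kappa)$. Expanding in powers of $1/w$ and using \eqref{eq:moments}, we find that for large $|w|$
\begin{equation}\label{eq:cauchy}
\Phi(w)=\int\frac{d\nu(s)}{w-s}.
\end{equation}
By \eqref{eq:resolventset}, each point of $(0,\infty)$ is the center of an open disc in the resolvent set. Let $O$ be the union of these discs. Its intersections with the upper and lower half-planes are connected and unbounded, so \eqref{eq:cauchy} holds throughout $O\setminus\bbR$. Thus the Cauchy transform of $\nu$ has no jump across $(0,\infty)$, and Stieltjes inversion gives $\nu=0$. Since $\calT$ is faithful and $R$ is injective, $\Pi=0$. In particular $Z\wedge\Lambda=0$. \qed

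\section{Ballistic transport for states supported in a half-space}\label{sec:transport}
We first record what the continuity equation says when $Z=1$. Let
\[
N_j(E)=\calT\big(U^{-j}\one_{(-\infty,E]}(H)\big),\qquad j\in\bbZ.
\]
These are the Fourier coefficients, with respect to $k$, of the integrated density of states of $H(k)$. For a bounded Borel set $S$, the operator $v\one_S(H)=\Gamma R^{-2}\one_S(H)$ is bounded and lies in $L^1(\calT)$.

\begin{proposition}\label{pr:flux}
For every bounded Borel set $S\subset\bbR$ and every $j\in\bbZ$,
\begin{equation}\label{eq:flux}
\calT\big(U^{-j}v\one_S(H)\big)=ijL\int_SN_j(E)\,dE .
\end{equation}
\end{proposition}
\begin{proof}
We have $\calT(U^{-j}R^m)=m\int(E+a)^{-m-1}N_j(E)\,dE$ for $m\geq2d$. The integral converges absolutely by \eqref{eq:Rd}, since $|N_j|\leq N_0$. So \eqref{eq:cont}, with $\Pi=1$, says that the finite complex measures
\[
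S\mapsto\calT\big(U^{-j}R^{2d-1}\Gamma\one_S(H)\big)\qquad\text{and}\qquad ijL\,(E+a)^{-2d-1}N_j(E)\,dE
\]
have the same moments in the bounded variable $(E+a)^{-1}$. Hence they are equal. Multiplying by $(E+a)^{2d+1}$ gives \eqref{eq:flux}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from \eqref{eq:heis} and Proposition~\ref{pr:exist}, which also give $t^{-1}Y_H(t)\psi\to v\psi$.

Apply Theorem~\ref{thm:rigid} to the projection $Z$ onto $\ker\Gamma$. Almost surely, $\ker\Gamma$ contains no non-zero function supported in $\{y\geq0\}$. Since $\ker\Gamma$ is invariant under $U$, the same holds for every half-space $\{y\geq c\}$. The reflection $y\mapsto-y$ preserves our hypotheses, so it holds for $\{y\leq c\}$ as well. This proves (2). Part (3) follows because $\calH_{\mathrm{ac}}(H)^\perp\subset\ker\Gamma$ by Proposition~\ref{pr:sing}.

Finally, let $\bbG=\bbZ$. Then $N_1$ has compact support, because $\calT(U^{-1})=0$. By \eqref{eq:flux} and integration by parts,
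\[
\calT(U^{-1}vH^{L-1})=iL\int E^{L-1}N_1(E)\,dE=-i\,\calT(U^{-1}H^L)=-iL.
\]
The last step uses that exactly one path of length $L$ joins $r$ to $r+(0,L)$. By stationarity, $\calT(v^2)=L\,\bbE\|v\delta_0\|^2$. The Cauchy--Schwarz inequality now gives
\[
L\leq\|H\|^{L-1}\calT(1)^{1/2}\calT(v^2)^{1/2}\leq L(2d+M)^{L-1}\big(\bbE\|v\delta_0\|^2\big)^{1/2},
\]
which is \eqref{eq:speed}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:anderson}]
The potential is stationary and partially periodic, so only the last assertion needs proof. For real $k$, the fiber $H(k)$ is an Anderson model on $\bbZ^{d-1}\times(\bbZ/L\bbZ)$ with nearest-neighbor hopping of modulus at most $2$. For large $M$, the fractional moment method \cite{Ai}, \cite[Ch.~10]{AW} gives
\[
\bbE\sup_t\big|\langle\delta_r,e^{-itH(k)}\delta_{r'}\rangle\big|\leq Ce^{-c|x-x'|},
\]
with constants that do not depend on $k$. Since $X$ commutes with the Floquet transform, it follows that $\bbE\sup_t\|Xe^{-itH}\delta_r\|^2<\infty$ for every $r\in\bbZ^d$. So almost surely $X_H(t)\psi$ is bounded in $t$ for every finitely supported $\psi$.
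\end{proof}

\section{Transport and spectrum at high energies}\label{sec:high}
In this section $\bbG=\bbR$ and $L=1$. Until Section~\ref{sec:BS}, the potential is ergodic.

\subsection{The energies that carry transport}
\begin{lemma}\label{lem:Sigma}
There is a non-random measurable set $\Sigma\subset\bbR$ such that almost surely, for all Borel sets $S$,
\[
\Gamma_\omega\one_S(H_\omega)\neq0\quad\Longleftrightarrow\quad|S\cap\Sigma|>0.
\]
For each $j\neq0$, the function $N_j$ vanishes almost everywhere outside $\Sigma$.
\end{lemma}
\begin{proof}
Let $(\varphi_l)$ be an orthonormal basis of $\calH$, and set
\[
\mu_\omega(S)=\sum_l2^{-l}\|\one_S(H_\omega)\Gamma_\omega\varphi_l\|^2.
\]
Then $\mu_\omega(S)=0$ if and only if $\Gamma_\omega\one_S(H_\omega)=0$. By Proposition~\ref{pr:sing}, $\mu_\omega$ is almost surely absolutely continuous. Let $h(\omega,E)$ be a jointly measurable version of its density.

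For each $r$, the pairs $(H,\Gamma)$ at $\omega$ and at $\theta_r\omega$ are almost surely unitarily equivalent, so $\mu_\omega$ and $\mu_{\theta_r\omega}$ have the same null sets. By Fubini's theorem, for almost every $E$ the event $\{h(\cdot,E)>0\}$ is invariant modulo null sets under all $\theta_r$ with $r\in\mathbb Q^d$. The action is strongly continuous on $L^2(\Omega)$, so the event is invariant under all $\theta_r$ and has probability $0$ or $1$. Let $\Sigma$ be the set of $E$ for which the probability is $1$. A second use of Fubini's theorem gives the first claim. The second follows by applying \eqref{eq:flux} to bounded Borel sets disjoint from $\Sigma$.
\end{proof}

\subsection{Fourier coefficients of the counting function}
Write $\lambda=\sqrt E$. For $V=0$, the coefficients $N_j$ are
\[
N_j^0(E)=(2\pi)^{-d}\int_{|\xi|\leq\lambda}e^{ij\xi_d}\,d\xi .
\]
For $j=1,2$ this gives
\begin{align*}
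N_j^0(E)&=\frac{\lambda J_1(j\lambda)}{2\pi j}=\frac{\lambda^{1/2}}{\sqrt2\,(\pi j)^{3/2}}\Big(\cos\big(j\lambda-\tfrac{3\pi}4\big)+O(\lambda^{-1})\Big)&&(d=2),\\
N_j^0(E)&=\frac{\sin j\lambda-j\lambda\cos j\lambda}{2\pi^2j^3}&&(d=3),
\end{align*}
where $J_1$ is the Bessel function. The periodic functions $\cos(\lambda-\frac{3\pi}4)$ and $\cos(2\lambda-\frac{3\pi}4)$ have no common zero, and neither do $\cos\lambda$ and $\cos2\lambda$. So there are absolute constants $c,\lambda_0>0$ such that, for $d\in\{2,3\}$,
\begin{equation}\label{eq:free}
\max_{j=1,2}|N_j^0(E)|\geq c\lambda^{(d-1)/2}\qquad\text{whenever }\lambda\geq\lambda_0 .
\end{equation}

\begin{proposition}\label{pr:compare}
Let $j\in\{1,2\}$.
\begin{enumerate}
\item If $d=2$, then $|\Re N_j(E)-N_j^0(E)|\leq CM$ for all $E>0$, with an absolute constant $C$.
\item If $d=3$ and $\bbE V(0)=0$, then $\Re N_j(E)-N_j^0(E)=o(\lambda)$ as $E\to\infty$.
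\end{enumerate}
\end{proposition}

For $d=3$, shifting the energy by $\pm M$ gives only an error $O(M\lambda)$, which is comparable to \eqref{eq:free}. The improvement comes from the following lemma. For $\eta>0$, let $\rho=\rho_{E,\eta}$ denote both the function $(\,||\xi|^2-E|+\eta)^{-1}$ and the corresponding Fourier multiplier.

\begin{lemma}\label{lem:HS}
Let $d=3$ and $\bbE V(0)=0$. For fixed $\eta>0$, the operator $B_E=\rho^{1/2}V\rho^{1/2}\in\calM$ satisfies $\calT(B_E^2)=o(\lambda)$ as $E\to\infty$.
\end{lemma}
\begin{proof}
By Bochner's theorem, $\bbE\, V(0)V(r)=\int e^{ib\cdot r}\,d\sigma(b)$ for a finite positive measure $\sigma$. By the mean ergodic theorem, $\sigma(\{0\})=(\bbE V(0))^2=0$. The convolution kernel $\check\rho$ of $\rho$ is real, even, and square integrable, so
\begin{equation}\label{eq:HS}
\calT(B_E^2)=\calT(\rho V\rho V)=\int\check\rho(r)^2\,\bbE\, V(0)V(r)\,dr=(2\pi)^{-3}\int I_E(b)\,d\sigma(b),
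\end{equation}
where $I_E(b)=\int\rho(\xi)\rho(\xi+b)\,d\xi$. Let $\lambda\geq1$. Using $s^{1/2}\leq\lambda+|s-E|^{1/2}$, we find
\[
I_E(b)\leq\|\rho\|_{L^2}^2=2\pi\int_0^\infty\frac{s^{1/2}\,ds}{(|s-E|+\eta)^2}\leq C_\eta\lambda .
\]
In the same way, for $D\geq1$, the integral of $\rho^2$ outside the shell $\{||\xi|^2-E|\leq D\}$ is at most $C\lambda D^{-1/2}$.

Now fix $b\neq0$. If $\xi$ and $\xi+b$ both lie in the shell, then $|2\xi\cdot b+|b|^2|\leq2D$. This confines $\xi$ to a layer of thickness $2D/|b|$. Every plane meets the shell in a set of area at most $2\pi D$, so these $\xi$ contribute at most $4\pi D^2/(\eta^2|b|)$ to $I_E(b)$. By the Cauchy--Schwarz inequality, the other $\xi$ contribute at most $C_\eta\lambda D^{-1/4}$. As $D$ is arbitrary, $I_E(b)/\lambda\to0$. The lemma follows from \eqref{eq:HS} by dominated convergence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:compare}]
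Let $g$ be either of the operators $2\pm\frac12(U^j+U^{-j})$. It is central in $\calM$ and $1\leq g\leq3$, so $\calT_g=\calT(g\,\cdot)$ is again a faithful normal semifinite trace. Put
\[
p_E=\one_{(-\infty,E]}(H),\qquad n(E)=\calT_g(p_E),\qquad n^0(E)=\calT_g\big(\one_{(-\infty,E]}(H_0)\big).
\]
The two choices of $g$ give values of $n(E)$ that differ by $2\Re N_j(E)$. So it suffices to estimate $n(E)-n^0(E)$.

Let $d=2$. Since $H\leq H_0+M$, the projection $p_E$ is injective on $\Ran\one_{(-\infty,E-M]}(H_0)$. By (T2), and by the same argument with $H$ and $H_0$ exchanged,
\[
n^0(E-M)\leq n(E)\leq n^0(E+M).
\]
The free density of states is at most $1/4\pi$, so the outer terms differ by at most $3M/2\pi$. This proves (1).

Let $d=3$, fix $\eta>0$, and define
\[
q=\one_{(1/4,\infty)}(|B_E|),\qquad p_-=\one_{(-\infty,E-\eta]}(H_0),\qquad p_+=\one_{(E+\eta,\infty)}(H_0).
\]
By Lemma~\ref{lem:HS}, $\calT_g(q)\leq48\,\calT(B_E^2)=o(\lambda)$. Suppose that $u=\rho^{1/2}w$ with $0\neq w\in\Ran(p_\pm\wedge q^\perp)$. Then $u\in\Ran p_\pm$, where $|H_0-E|\geq\eta$. Hence, in the sense of forms,
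\[
|\langle u,Vu\rangle|=|\langle w,B_Ew\rangle|\leq\tfrac14\|w\|^2=\tfrac14\langle u,(|H_0-E|+\eta)u\rangle\leq\tfrac12\langle u,|H_0-E|u\rangle ,
\]
and therefore
\begin{equation}\label{eq:sign}
\pm\langle u,(H-E)u\rangle>0 .
\end{equation}
The lower sign in \eqref{eq:sign} shows that $p_E\rho^{1/2}$ is injective on $\Ran(p_-\wedge q^\perp)$. The upper sign shows that the bounded operator $(p_+^\perp\vee q)\rho^{-1/2}p_E$ is injective on $\Ran p_E$. By (T2),
\[
n^0(E-\eta)-\calT_g(q)\leq n(E)\leq n^0(E+\eta)+\calT_g(q).
\]
For large $E$ we have $n^0(E+\eta)-n^0(E-\eta)\leq C\eta\lambda$ with an absolute constant $C$. Thus $\limsup\lambda^{-1}|n(E)-n^0(E)|\leq C\eta$. Letting $\eta\to0$ proves (2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:high}}
By Proposition~\ref{pr:sing}, $\Ran\Gamma\subset\calH_{\mathrm{ac}}(H)$. So Lemma~\ref{lem:Sigma} shows that, almost surely,
\begin{equation}\label{eq:ac}
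|S\cap\Sigma|>0\quad\Longrightarrow\quad\one_S(H)\calH_{\mathrm{ac}}(H)\neq\{0\}.
\end{equation}

First let $d$ be arbitrary. The kernel of $e^{-sH}$ lies between $e^{-sM}$ and $e^{sM}$ times the free heat kernel. Hence, for $s>0$,
\[
s\int e^{-sE}N_1(E)\,dE=\calT(U^{-1}e^{-sH})\in[e^{-sM},e^{sM}]\cdot(4\pi s)^{-d/2}e^{-1/(4s)}.
\]
If $N_1$ vanished almost everywhere on some half-line $[E,\infty)$, the left side would be an entire function of $s$. This is impossible, since it is positive for $s>0$ and vanishes to infinite order as $s\downarrow0$. So $|\Sigma\cap[E,\infty)|>0$ for every $E$, and $\sigma_{\mathrm{ac}}(H)$ is unbounded by \eqref{eq:ac}.

Now let $d\in\{2,3\}$. If $d=3$, we shift the energy so that $\bbE V(0)=0$. By \eqref{eq:free} and Proposition~\ref{pr:compare}, there is $E_0$ such that for every $E\geq E_0$ at least one of $N_1(E)$ and $N_2(E)$ is non-zero. For $d=2$ it suffices that $\lambda\geq\lambda_0$ and $c\lambda^{1/2}>CM$, which gives the stated value of $E_0$ after rescaling. By Lemma~\ref{lem:Sigma}, $\Sigma$ contains almost every point of $[E_0,\infty)$. Part (1) now follows from \eqref{eq:ac}.

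For (2), consider the states $\psi=\phi(H)u$ with $\phi\in C_c^\infty(I)$ and $u\in C_c^\infty(\bbR^d)$. By \eqref{eq:heis} we have $\|\vec Qe^{-itH}u\|\leq C(1+|t|)$, so Fourier inversion shows that $\psi\in\calD$. These states span a dense subspace of $\Ran\one_I(H)$. Since $\Gamma\one_I(H)\neq0$, one of them satisfies $v\psi\neq0$. \qed

\subsection{Proof of Theorem~\ref{thm:BS}}\label{sec:BS}
After a rotation and a rescaling, $V$ is $1$-periodic in $y$. Let $\Omega$ be the weak-$*$ closure of the set of translates of $V$ in $L^\infty(\bbR^d)$. It is compact and metrizable, and $\bbR^d$ acts on it continuously by translation. So it carries an ergodic invariant probability measure. Let $f(\omega)$ be the upper limit of the averages of $\omega$ over the balls $\{|r|<1/n\}$. By Lebesgue's differentiation theorem, $f(\theta_r\omega)=\omega(r)$ for almost every $r$. This is a partially periodic ergodic potential, and Theorem~\ref{thm:high} provides an $\omega\in\Omega$ for which $\sigma(-\Delta+\omega)$ contains a half-line.

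It remains to check that $\sigma(-\Delta+\omega)\subset\sigma(-\Delta+V)$. Let $V_n$ be translates of $V$ that converge weak-$*$ to $\omega$. For $u\in L^2$, the functions $(\omega-V_n)u$ tend weakly to $0$ and are dominated by $2\|V\|_\infty|u|$. By Rellich's theorem they tend to $0$ in $H^{-2}(\bbR^d)$. The resolvents $(-\Delta+V_n-i)^{-1}$ are uniformly bounded from $H^{-2}$ to $L^2$, so the resolvent identity shows that $-\Delta+V_n\to-\Delta+\omega$ in the strong resolvent sense. All of the operators $-\Delta+V_n$ have spectrum $\sigma(-\Delta+V)$, and the inclusion follows. \qed

\appendix
\section{Existence of the asymptotic velocity}\label{app:exist}
We use the following theorem of Lance \cite{La}. Let $\alpha$ be an automorphism of a von Neumann algebra that preserves a faithful normal state $\varrho$. For each element $A$ there is an element $\bar A$ such that, for every $\varepsilon>0$, some projection $q$ in the algebra satisfies $\varrho(q)>1-\varepsilon$ and
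\[
\lim_{N\to\infty}\Big\|\Big(\frac1N\sum_{l=0}^{N-1}\alpha^l(A)-\bar A\Big)q\Big\|=0 .
\]

\begin{proof}[Proof of Proposition~\ref{pr:exist}]
Let $P$ be a component of $\vec P$, and let $p_n=\one_{(-\infty,n]}(H)$, with $n$ so large that $p_n\neq0$. By \eqref{eq:Rd}, $\calT(p_n)<\infty$. Apply Lance's theorem to the algebra $p_n\calM p_n$ with its normalized trace, to conjugation by $e^{iH}$, and to $A=\langle p_nPp_n\rangle_1$. The ergodic averages are $\langle p_nPp_n\rangle_N$. We obtain projections $q_l\leq p_n$ with $\calT(p_n-q_l)\to0$ such that $\langle p_nPp_n\rangle_Nq_l$ converges in norm for each $l$.

By faithfulness, $\bigvee_lq_l=p_n$. So almost surely the ranges of the $q_l$ span a dense subspace of $\Ran p_n$. The averages are uniformly bounded, and $\langle p_nPp_n\rangle_t-\langle p_nPp_n\rangle_{\lfloor t\rfloor}=O(1/t)$. Hence almost surely $\langle p_nPp_n\rangle_t$ converges strongly for every integer $n$.

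The operator $R^{-1/2}Pp_n$ is bounded; on $\bbR^d$ this is because $p_n$ maps boundedly into $H^2$. Thus, uniformly in $t$ and for $n'\geq n$,
\[
\|\langle P\rangle_tp_n-\langle p_{n'}Pp_{n'}\rangle_tp_n\|\leq\|p_{n'}^\perp Pp_n\|\leq(n'+a)^{-1/2}\|R^{-1/2}Pp_n\|.
\]
Letting $n'\to\infty$ shows that $\langle P\rangle_tp_n$ converges strongly. The operators $\langle P\rangle_tR^{1/2}$ are bounded by $\|PR^{1/2}\|$ and converge on the dense set $\bigcup_n\Ran p_n$, so they converge strongly. Since $\Ran R^{1/2}$ is the form domain, the proof is complete.
\end{proof}

\section{Absence of ballistic transport for singular states}\label{app:sing}
Let $A=R^{2d}$. This operator has the same singular subspace as $H$, because $E\mapsto(E+a)^{-2d}$ is a diffeomorphism on $(-a,\infty)$. We consider the current through the plane $y=0$,
\[
I=i[A,\Lambda]=i\sum_{n,n'}(\one_{n'\geq0}-\one_{n\geq0})\,\chi_nA\chi_{n'} .
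\]

\begin{lemma}\label{lem:current}
We have $I\in L^1(\tau)$. If $B\in\calM$ commutes with $H$, then
\[
\tau(BI)=-\frac{2d}{L}\,\calT(BR^{2d-1}\Gamma).
\]
\end{lemma}
\begin{proof}
Write $A^{(j)}=\chi_0U^{-j}A\chi_0$, and define $B^{(j)}$ in the same way. By Lemma~\ref{lem:F} with $Z=1$, the norms $\|\chi_nA\chi_{n'}\|_1=\|A^{(n-n')}\|_1$ decay exponentially in $|n-n'|$. So the series for $I$ converges absolutely in $L^1(\tau)$. Since $\sum_{n'}(\one_{n'\geq0}-\one_{n'+j\geq0})=-j$, we get
\[
\tau(BI)=\sum_j(-ij)\,\tau\big(B^{(-j)}A^{(j)}\big)=\frac{d}{dh}\Big|_{h=0}\calT\big(BR_h^{2d}\big)=2d\,\calT(BR^{2d-1}\dot R).
\]
Now use \eqref{eq:Rdot}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:sing}]
By Lemma~\ref{lem:current}, $\tau(\Gamma P_{\mathrm s}I)$ is a non-zero multiple of $\calT(P_{\mathrm s}\Gamma R^{2d-1}\Gamma P_{\mathrm s})$. Since $\calT$ is faithful and $R$ is positive and injective, it suffices to show that $\tau(\Gamma P_{\mathrm s}I)=0$.

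For $s\in\bbR$ and $0<\varepsilon\leq1$, let
\[
G=(A-s-i\varepsilon)^{-1},\qquad K=\sqrt\varepsilon\,P_{\mathrm s}G,\qquad J=KIK^* .
\]
We have $\int K^*K\,ds=\pi P_{\mathrm s}$, and $K$ commutes with $\Gamma$. Hence
\begin{equation}\label{eq:landauer}
|\tau(\Gamma P_{\mathrm s}I)|=\frac1\pi\Big|\int\tau(\Gamma J)\,ds\Big|\leq\frac{\|\Gamma\|}{\pi}\int\|J\|_1\,ds .
\end{equation}
We show that the last integral tends to $0$ with $\varepsilon$. The key point is that $J$ is uniformly bounded, because $I$ is a commutator:
\[
G[A,\Lambda]G^*=\Lambda G^*-G\Lambda+2i\varepsilon\,G\Lambda G^*,\qquad\text{so that}\qquad\|J\|\leq4 .
\]

Let $(\varphi_l)_{l\geq1}$ be an orthonormal basis of $L^2(\calC)$. Let $q_N\in\calA$ be the projection onto the closed span of the $T_r\varphi_l$ with $l\leq N$ and $r\in\bbZ^{d-1}\times\{0\}$. Then $q_N\uparrow1$, so $I_N=I-q_NIq_N$ tends to $0$ in $L^1(\tau)$ by (T1). Put $\Xi=Kq_N$, so that $J=\Xi I\Xi^*+KI_NK^*$. Splitting $I_N$ into its positive and negative parts gives
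\begin{equation}\label{eq:tail}
\int\|KI_NK^*\|_1\,ds\leq\pi\|I_N\|_1 .
\end{equation}

Let $p=\one_{(1,\infty)}(\Xi\Xi^*)$ and $\phi(u)=\min(u,1)$. From $J=Jp+pJp^\perp+p^\perp Jp^\perp$ and $\|J\|\leq4$ we obtain
\begin{equation}\label{eq:split}
\begin{split}
\|J\|_1&\leq8\tau(p)+\|I\|\,\tau(p^\perp\Xi\Xi^*)+\|KI_NK^*\|_1\\
&\leq(8+\|I\|)\,\tau\big(\phi(\Xi\Xi^*)\big)+\|KI_NK^*\|_1 .
\end{split}
\end{equation}
By the polar decomposition of $\Xi$ and the concavity of $\phi$,
\[
\tau\big(\phi(\Xi\Xi^*)\big)=\tau\big(\phi(\Xi^*\Xi)\big)=\bbE\sum_{l\leq N}\langle\varphi_l,\phi(\Xi^*\Xi)\varphi_l\rangle\leq\bbE\sum_{l\leq N}\phi\big(\|K\varphi_l\|^2\big).
\]
As a function of $s+i\varepsilon$, the quantity $\|K\varphi_l\|^2$ is $\pi$ times the Poisson integral of the spectral measure of $P_{\mathrm s}\varphi_l$ for $A$. This measure is singular, has mass at most $1$, and is supported in $[0,\|A\|]$. By Fatou's theorem, $\|K\varphi_l\|^2\to0$ as $\varepsilon\to0$ for almost every $s$. Moreover, $\phi(\|K\varphi_l\|^2)$ is bounded by the integrable function $\min\big(1,\operatorname{dist}(s,[0,\|A\|])^{-2}\big)$. Dominated convergence, together with \eqref{eq:tail} and \eqref{eq:split}, gives
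\[
\limsup_{\varepsilon\to0}\int\|J\|_1\,ds\leq\pi\|I_N\|_1 .
\]
Letting $N\to\infty$ and using \eqref{eq:landauer} completes the proof.
\end{proof}

\end{document}
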